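\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\umax}{\overline{u}}
\newcommand{\umin}{\underline{u}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Singular solutions on cones]{Singular solutions to critical semilinear equations on cones with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study positive solutions of $(-\Delta)^m u=|x|^{-\frac{n+2m}{2}}g(|x|^{\frac{n-2m}{2}}u)$ on a cone with nonnegative Ricci curvature over a closed manifold $M$ other than the unit sphere. We show that the methods of moving spheres and planes apply, although the cone need not have any reflections. For $m=1$ all solutions are radial. In particular, if $M$ is Einstein, every metric of constant scalar curvature conformal to $S^1\times M$ is a Delaunay metric. For every $m<n/2$ we prove radial symmetry under a bound and a condition at one end, and deduce an Obata-type theorem for the $Q$-curvature of order $2m$.
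\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns positive solutions $u\in C^{2m}(\C)$ of the equation
\begin{equation}\label{eq}
(-\Delta)^m u=|x|^{-\frac{n+2m}{2}}\,g\big(|x|^{\frac{n-2m}{2}}u\big)\qquad\text{in }\C .
\end{equation}
Here $m$ is an integer with $1\le m<n/2$, and $\C=(0,\infty)\times M$ is the cone with metric $dr^2+r^2h$ over a closed connected Riemannian manifold $(M,h)$ of dimension $n-1$. We write $|x|=r$ for $x=(r,\omega)$ and call a function radial if it does not depend on $\omega$. Solutions may be singular both at the tip and at infinity. Throughout, the cone has nonnegative Ricci curvature, that is,
\begin{equation}\label{ric}
\Ric_h\ge (n-2)\,h .
\end{equation}

If $M$ is the unit sphere, then $\C=\R^n\setminus\{0\}$ and the singular solutions are known. For the critical power they were classified by Caffarelli, Gidas and Spruck \cite{CGS} when $m=1$, by Lin \cite{Lin} and Frank and K\"onig \cite{FK1} when $m=2$, and by K\"onig \cite{Ko} for all $m$. Frank and K\"onig \cite{FK2} treated a general nonlinearity for $m=2$. In all these cases one first obtains radial symmetry by reflecting the solution in planes or spheres, and then studies an ODE. The ODE does not depend on $M$. The first step, on the other hand, seems tied to the symmetries of $\R^n$, and a manifold satisfying \eqref{ric} may have no isometries at all.

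Our aim is to show that \eqref{ric} can replace these symmetries. \emph{From now on $M$ is not isometric to the unit sphere.} By the theorems of Myers and Cheng \cite{Ch}, this means that
\begin{equation}\label{diam}
\diam M<\pi .
\end{equation}

The main example is $g(s)=s^p$ with $p=\frac{n+2m}{n-2m}$. If equality holds in \eqref{ric}, then $\C$ is Ricci-flat and $(-\Delta)^m$ is its conformally covariant operator of order $2m$, see \cite{Go}. Equation \eqref{eq} then describes the metrics of constant positive $Q$-curvature (scalar curvature if $m=1$) conformal to the cylinder $\R\times M$. As in \cite{FK2}, we also allow weighted subcritical powers and Hardy terms, which correspond to $g(s)=\beta s+s^q$ with $\beta\ge0$ and $1<q\le p$. Our basic assumption is
\begin{equation}\label{g1}
g\in C^1((0,\infty)),\qquad g(s)>0,\qquad g'(s)\le p\,\frac{g(s)}{s}\qquad\text{for all }s>0 .
\end{equation}

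We begin with the second order equation, for which no hypothesis on $u$ is needed.

\begin{theorem}[Radial symmetry]\label{thm1}
Let $m=1$ and let $g$ satisfy \eqref{g1}. Then every positive solution of \eqref{eq} is radial and strictly decreasing.
\end{theorem}

Some geometric assumption is necessary. If $g(s)=s^p$ and the first positive eigenvalue of $-\Delta_h$ is less than $n-2$, then minimizing the Sobolev quotient on $M$ produces a nonradial solution homogeneous of degree $-\frac{n-2}{2}$.

The theorem has a local counterpart. We use the notation
$$
\umax(r)=\max_M u(r,\cdot),\qquad \umin(r)=\min_M u(r,\cdot).
$$

\begin{theorem}[Isolated singularities]\label{thm2}
Let $u$ be a positive $C^2$ solution of $-\Delta u=u^{\frac{n+2}{n-2}}$ in $\{x\in\C:|x|<2\}$. Then there is a constant $C$ such that, for $0<r\le1$,
$$
\umax(r)\le C r^{-\frac{n-2}{2}}\qquad\text{and}\qquad \umax(r)\le(1+Cr)\,\umin(r).
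$$
\end{theorem}

This extends the asymptotic symmetry theorem of \cite{CGS} to conical points, in every dimension. At a smooth point of a general Riemannian manifold the behavior of singular solutions depends on the dimension; see \cite{HJWXZ} and the discussion in \cite{Ko}.

We turn to equations of arbitrary order. Put $a=\frac{n-2m}{2}$ and $a_j=a+2j$. In the Emden--Fowler variables $u(r,\omega)=r^{-a}v(t,\omega)$, $t=\ln r$, equation \eqref{eq} reads
\begin{equation}\label{cyl}
L_{m-1}\cdots L_0\,v=g(v),\qquad L_j=-\Delta_h+(a_j-\partial_t)(a_{m-1-j}+\partial_t),
\end{equation}
on $\R\times M$. It is invariant under $t\mapsto-t$. For radial solutions it becomes
\begin{equation}\label{ode}
\prod_{j=0}^{m-1}\Big(-\frac{d^2}{dt^2}+a_j^2\Big)v=g(v)\qquad\text{in }\R .
\end{equation}
In addition to \eqref{g1} we now require
\begin{equation}\label{g2}
g\in C^1([0,\infty)),\quad g(0)=0,\quad g'>0\text{ on }(0,\infty),\quad g'(0)<\prod_{j=0}^{m-1}a_j^2 .
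\end{equation}
For $m=2$, conditions \eqref{g1} and \eqref{g2} follow from the assumptions of \cite{FK2}.

\begin{theorem}[Radial symmetry in higher order]\label{thm3}
Let $1\le m<n/2$, let $g$ satisfy \eqref{g1} and \eqref{g2}, and let $u$ be a positive solution of \eqref{eq} such that $v$ is bounded. Suppose that at one of the two ends $t\to\pm\infty$ either
\begin{enumerate}
\item[(a)] $\max_M v(t,\cdot)\to0$, or
\item[(b)] $\liminf\min_M v(t,\cdot)>0$ and $\max_M v(t,\cdot)-\min_M v(t,\cdot)\to0$.
\end{enumerate}
Then $u$ is radial and strictly decreasing.
\end{theorem}

For $m\ge2$ this falls short of Theorem \ref{thm1}. We do not know whether the bound and the condition at one end can be removed. The reason is that we can move spheres only in second order, whereas planes can be moved in every order but need a starting position.

Together with the known results on \eqref{ode}, these theorems give a classification. Let $g(s)=s^p$ and $\varepsilon_0=(\prod_j a_j^2)^{1/(p-1)}$. For $0<\varepsilon\le\varepsilon_0$ we denote by $v_\varepsilon$ the periodic (Delaunay) solution of \eqref{ode} with $v_\varepsilon(0)=\min v_\varepsilon=\varepsilon$, which is constant for $\varepsilon=\varepsilon_0$. We denote by $v_0$ the solution which is a positive multiple of $(\cosh t)^{-a}$.

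\begin{theorem}[Classification]\label{thm4}
Let $g(s)=s^p$ and let $u$ be a positive solution of \eqref{eq}.
\begin{enumerate}
\item[(i)] If $m=1$, or if $u$ satisfies the hypotheses of Theorem \ref{thm3}, then
$$
u(x)=|x|^{-a}v_\varepsilon(\ln|x|+\tau)\qquad\text{for some }\varepsilon\in[0,\varepsilon_0],\ \tau\in\R .
$$
\item[(ii)] If $u\in L^{p+1}(\C)$, then this formula holds with $\varepsilon=0$, for every $m$.
\end{enumerate}
\end{theorem}

In the same way, for $m=2$ and $g$ as in \cite{FK2}, the solutions in Theorem \ref{thm3} are the constant, periodic and homoclinic ones listed in \cite[Theorem 3]{FK2}.

Theorem \ref{thm4} has the following geometric meaning when $M$ is Einstein with $\Ric_h=(n-2)h$. By (i), the conformal factor of every metric of constant scalar curvature conformal to a product $S^1\times M$ depends on the circle variable only. Hence Schoen's description \cite{Sc} of these metrics on $S^1\times\mathbb S^{n-1}$ holds with any such $M$ in place of the sphere. By (ii), every metric of finite volume and constant positive $Q$-curvature of order $2m$ conformal to $\R\times M$ is homothetic to the Einstein metric $d\phi^2+\sin^2\phi\,h$.

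The closest earlier results that we know rely on integral identities or on symmetrization. The identity of Obata \cite{Ob}, developed in \cite{GS,BVV}, gives rigidity on closed manifolds, and V\'etois \cite{Ve} extended Obata's theorem to the $Q$-curvature of order four. On $\R\times M$, Dolbeault, Esteban and Loss \cite{DEL} proved symmetry of finite energy solutions for subcritical powers, and Licois and V\'eron \cite{LV} gave criteria involving the size of the solution. Petean \cite{Pe} computed the Yamabe constant of $\R\times M$, a result which concerns minimizers. The works \cite{DEL,LV,Pe} are all in second order. Obata's identity detects Einstein metrics, and Delaunay metrics are not Einstein. To our knowledge, Theorems \ref{thm1} and \ref{thm2} are new for general $M$, even if $M$ is Einstein, and so is Theorem \ref{thm3} for $m\ge2$.

The idea of the proofs is to let the reflections act on $\R^n$ rather than on $\C$. To a point of $\R^n$ and its mirror image we attach all pairs of points of $\C$ which have the same distances from the tip and are no further apart. Minimizing the usual difference over these pairs gives a function on a Euclidean ball or half-space, and we prove that it is a supersolution of the usual equation. The way in which \eqref{ric} enters comes from the mirror coupling of Kendall and Cranston \cite{Ke,Cr} and the two-point maximum principle of Andrews and Clutterbuck \cite{AC}. The rest follows the Euclidean arguments of \cite{BN,LZ,LZh,JLX}.

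Section \ref{sec:spheres} contains this comparison and the proofs of Theorems \ref{thm1} and \ref{thm2}. In Section \ref{sec:planes} we reduce Theorem \ref{thm3} to a one-dimensional inequality. We verify this inequality in Section \ref{sec:ode}, where we also deduce Theorem \ref{thm4}.

\section{Method of moving spheres}\label{sec:spheres}

Let $\alpha=\frac{n-2}{2}$. We write $\xi,\eta$ for points of $\R^n$ and $x,y$ for points of $\C$. We use two kinds of reflections $\sigma$ of $\R^n$. Each comes with a domain $\Omega$, a conformal factor $k$ and an axis $\ell$:
\begin{enumerate}
\item[(S)] $\Omega=B_\rho(c)$ with $0<\rho<|c|$, $\ k(\xi)=\rho^2/|\xi-c|^2$, $\ \sigma\xi=c+k(\xi)(\xi-c)$, $\ \ell=\R c$;
\item[(P)] $\Omega=\{\xi_1>\mu\}$ with $\mu>0$, $\ k=1$, $\ \sigma\xi=(2\mu-\xi_1,\xi_2,\dots,\xi_n)$, $\ \ell=\R e_1$.
\end{enumerate}
With $\kappa=|c|^2-\rho^2>0$ we have, in the two cases respectively,
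\begin{equation}\label{norms}
|\sigma\xi|^2=\kappa+k(\xi)\,(|\xi|^2-\kappa),\qquad |\sigma\xi|^2=|\xi|^2-4\mu(\xi_1-\mu).
\end{equation}
Let $\theta(\xi)\in[0,\pi]$ be the angle between $\xi$ and $\sigma\xi$. We call $(x,y)$ \emph{admissible} for $\xi$ if
$$
x=(|\xi|,\omega),\qquad y=(|\sigma\xi|,\omega'),\qquad d_M(\omega,\omega')\le\theta(\xi).
$$
The last condition is equivalent to $d_\C(x,y)\le|\xi-\sigma\xi|$. For $u\in C(\C)$ we define
$$
W[u](\xi)=\min\big\{k(\xi)^\alpha u(y)-u(x):\ (x,y)\text{ admissible for }\xi\big\}.
$$
This function is defined on $\overline\Omega$, except at $\sigma0$ and, in case (S), at $c$. Both points lie on $\ell$. Since $M$ is a compact geodesic space, $W[u]$ is continuous, jointly in $\xi$ and the parameters of $\sigma$. It vanishes on $\partial\Omega$, and
\begin{equation}\label{wide}
W[u](\xi)=k(\xi)^\alpha\,\umin(|\sigma\xi|)-\umax(|\xi|)\qquad\text{if }\theta(\xi)\ge\diam M .
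\end{equation}

Following Calabi \cite{Ca}, we say that $-\Delta w\ge A$ at $\xi_0$ \emph{in the barrier sense} if for every $\epsilon>0$ there is a $C^2$ function $\varphi\ge w$ near $\xi_0$ with $\varphi(\xi_0)=w(\xi_0)$ and $-\Delta\varphi(\xi_0)\ge A-\epsilon$. All our symmetry results rest on the next theorem.

\begin{theorem}\label{key}
Let $u\in C^2(\C)$ and $\xi_0\in\Omega\setminus\ell$, and let $(x,y)$ attain the minimum defining $W[u](\xi_0)$. Then, in the barrier sense at $\xi_0$,
$$
-\Delta W[u]\ \ge\ k(\xi_0)^{\alpha+2}(-\Delta u)(y)-(-\Delta u)(x).
$$
\end{theorem}

The proof is given in Subsection \ref{sec:key}. It uses $u$ only near $x$ and $y$.

\subsection{Preliminaries and proof of Theorem \ref{thm1}}

We denote by $\G_\Omega$ the Dirichlet Green operator of $-\Delta$ in $\Omega$, and we write $w_-=\max\{-w,0\}$.

\begin{lemma}\label{pot}
Let $w$ and $f\ge0$ be continuous on $\Omega\setminus\ell$, with $w_-$, $f$ and $\G_\Omega f$ bounded.
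\begin{enumerate}
\item[(a)] Suppose that $-\Delta w\ge-f$ in the barrier sense wherever $w<0$, and that $w_-\to0$ at $\partial\Omega$ and at infinity. Then $w_-\le\G_\Omega f$.
\item[(b)] Suppose that $w\ge0$ and $-\Delta w\ge-Lw$ in the barrier sense on a connected open set, for some constant $L$. Then $w>0$ or $w\equiv0$ on this set.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $-w_-$ satisfies the inequality in (a) on all of $\Omega\setminus\ell$, since $\varphi=0$ is a barrier where $w\ge0$. If $A>\sup f$ on a small ball, then $w_-+A|\xi|^2/(2n)$ cannot be touched from above there by a harmonic function, so it is subharmonic. A partition of unity gives $-\Delta w_-\le f$ in the sense of distributions in $\Omega\setminus\ell$. Thus $w_--\G_\Omega f$ is bounded and subharmonic off $\ell$. A line is polar for $n\ge3$, so this function extends subharmonically to $\Omega$ \cite[Theorem 5.2.1]{AG}, and (a) follows from the maximum principle. Part (b) is Calabi's strong maximum principle \cite{Ca}.
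\end{proof}

We note that $\Omega\setminus\ell$ is connected, again because $n\ge3$.

\begin{lemma}\label{super}
Let $u\in C^2(\C)$ satisfy $u>0$ and $-\Delta u>0$.
\begin{enumerate}
\item[(a)] The function $\umin$ is strictly decreasing, and $\umin(r)\ge\umin(1)\min\{1,r^{2-n}\}$.
\item[(b)] For every $\sigma$ of type {\rm(S)} or {\rm(P)} we have $W[u]\not\equiv0$.
\end{enumerate}
The monotonicity in {\rm(a)} also holds if $u$ is only defined for $|x|<2$.
\end{lemma}

\begin{proof}
If $u(r_0,\cdot)$ is minimal at $\omega_0$, then $u(\cdot,\omega_0)$ touches $\umin$ from above at $r_0$, and its radial Laplacian there is at most $\Delta u(r_0,\omega_0)<0$. Hence $\umin$ is a positive, strictly concave function of $r^{2-n}$. This variable ranges over $(0,\infty)$, or over a half-line unbounded above in the local case, and (a) follows.

For (b), observe that $\theta=\pi$ at points of $\ell$ arbitrarily close to $\sigma0$. In case (S) we also have $|\sigma0|^2=\kappa^2/|c|^2<\kappa$. By \eqref{diam} there is a point $\xi_0\in\Omega\setminus\ell$ with $\theta(\xi_0)>\diam M$ and, in case (S), $|\xi_0|^2<\kappa$. Move $\xi$ slightly along the sphere $|\xi|=|\xi_0|$ towards $\ell\cap\Omega$. Then $k$ does not decrease, and $|\sigma\xi|$ strictly decreases by \eqref{norms}. By \eqref{wide} and (a), $W[u]$ strictly increases.
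\end{proof}

Let $F(r,s)=r^{-a-2m}g(r^as)$, so that the right side of \eqref{eq} is $F(|x|,u)$. The last inequality in \eqref{g1} says that $F$ is nonincreasing in $r$.

\begin{proof}[Proof of Theorem \ref{thm1}]
Here $a=\alpha$. Fix $c\ne0$ and $\rho_1<|c|$. For $0<\rho\le\rho_1$ let $W_\rho=W[u]$ be the function associated with the ball $B_\rho(c)$.

\emph{Step 1.} We show that there is a constant $L$, independent of $\rho$, such that
\begin{equation}\label{lin}
-\Delta W_\rho\ge-L|W_\rho|\qquad\text{in }B_\rho(c)\setminus\ell
\end{equation}
in the barrier sense.

Let $(x,y)$ be a minimizing pair for $\xi$. By \eqref{norms},
$$
k^2|\xi|^2-|\sigma\xi|^2=(k-1)(k|\xi|^2+\kappa)>0,
$$
so $|y|/k<|x|$. Theorem \ref{key} and the monotonicity of $F$ give
\begin{align*}
-\Delta W_\rho&\ge F\big(|y|/k,\,k^\alpha u(y)\big)-F(|x|,u(x))\\
&\ge F\big(|x|,\,k^\alpha u(y)\big)-F(|x|,u(x)).
\end{align*}
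The quantities $|x|$ and $u(x)$ stay in a compact subset of $(0,\infty)$. Since $|y|\le2|c|\sqrt k$ and $k\ge1$, Lemma \ref{super}(a) shows that $k^\alpha u(y)$ is bounded below by a positive constant. As $F$ is positive and $C^1$, the last difference is at least $-L|k^\alpha u(y)-u(x)|$. This is \eqref{lin}.

\emph{Step 2.} We show that $W_\rho\ge0$ for all $\rho\le\rho_1$.

The function $N=(W_\rho)_-$ is bounded, and Lemma \ref{pot}(a) yields
$$
\sup N\le L\sup\G_\Omega N\le C_nL\,|\{W_\rho<0\}|^{2/n}\sup N .
$$
So there is an $\epsilon_0>0$ such that, for each $\rho\le\rho_1$,
\begin{equation}\label{dich}
W_\rho\ge0\qquad\text{or}\qquad|\{W_\rho<0\}|\ge\epsilon_0 .
\end{equation}
The set of $\rho\in(0,\rho_1]$ with $W_\rho\ge0$ therefore contains all small $\rho$, and it is relatively closed by continuity. If $\rho_0$ belongs to it, then $W_{\rho_0}>0$ off $\ell$ by Lemmas \ref{pot}(b) and \ref{super}(b). Dominated convergence gives $|\{W_\rho<0\}|\to0$ as $\rho\to\rho_0$. By \eqref{dich} the set is also relatively open, which proves the claim.

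\emph{Step 3.} We now know that $W[u]\ge0$ for every $\sigma$ of type (S). Given distinct points $\xi,\eta$ and $\tau>0$, put
\begin{equation}\label{mirror}
d=|\xi-\eta|,\qquad c=\xi+\tau\,\frac{\xi-\eta}{d},\qquad\rho^2=\tau(\tau+d).
\end{equation}
The inversion in $\partial B_\rho(c)$ maps $\xi$ to $\eta$, and $k(\xi)=1+d/\tau$. Choose $|\xi|=|\eta|=r$ with angle $\diam M$. Then $\kappa=r^2>0$, and \eqref{wide} gives
\begin{equation}\label{osc}
\umax(r)\le(1+2r/\tau)^\alpha\,\umin(r).
\end{equation}
Letting $\tau\to\infty$ we see that $u$ is radial. It is strictly decreasing by Lemma \ref{super}(a).
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

\emph{Step 1.} Let $0<\rho<|c|\le\frac14$ and suppose that
\begin{equation}\label{cond}
(2\rho^2)^\alpha\max\{\umax(r):\ |r-|c||\le2\rho^2\}<\umin(1).
\end{equation}
We claim that $W_\rho(\xi)\ge0$ whenever $\xi\in B_\rho(c)$ and $0<|\sigma\xi|\le1$.

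Condition \eqref{cond} remains valid when $\rho$ is decreased. The set $D_\rho=\{c\}\cup\sigma(\{|\eta|\ge1\})$ is a closed ball centered on $\ell$ and contained in $B_{2\rho^2}(c)$. On its boundary we have $k\ge1/(2\rho^2)$, so $W_\rho>0$ there by \eqref{cond}. Outside $D_\rho$ we have $k^\alpha u(y)\ge\umin(1)$, and \eqref{lin} follows as before.

We extend $(W_\rho)_-$ by zero to $D_\rho$ and repeat Step 2 of the previous proof. The set $B_\rho(c)\setminus(D_\rho\cup\ell)$ is connected, and the positivity on $\partial D_\rho$ replaces Lemma \ref{super}(b). This proves the claim.

\emph{Step 2.} Suppose that $s_i^\alpha\,\umax(s_i)\to\infty$ for some $s_i\to0$. Let $r_i$ maximize $(s_i/2-|r-s_i|)^\alpha\,\umax(r)$ on $|r-s_i|\le s_i/2$, and put
$$
\delta_i=s_i/2-|r_i-s_i|,\qquad\lambda_i=\umax(r_i)^{-1/\alpha}.
$$
Then $\delta_i\le r_i$ and $\delta_i/\lambda_i\to\infty$, and $\umax(r)\le2^\alpha\lambda_i^{-\alpha}$ for $|r-r_i|\le\delta_i/2$.

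Fix $\Lambda>0$ and let $\rho=\Lambda\lambda_i$. For large $i$, Step 1 applies to all $c$ with $||c|-r_i|\le\rho$, because the left side of \eqref{cond} is at most $(4\Lambda^2\lambda_i)^\alpha$.

Choose $x_i$ with $|x_i|=r_i$ and $u(x_i)=\umax(r_i)$, and let $0<d_\C(x_i,y)\le\rho$. Take $\xi,\eta$ with $|\xi|=r_i$, $|\eta|=|y|$ and $|\xi-\eta|=d_\C(x_i,y)$. Determine $\tau$ and $c$ from \eqref{mirror} with the given $\rho$. Then $\rho/2\le\tau\le\rho$, so $k(\xi)\le3$, and Step 1 gives $u(y)\ge3^{-\alpha}u(x_i)$. Hence
$$
-\Delta u\ge\tfrac19\,\lambda_i^{-2}\,u
$$
on the geodesic ball of radius $\rho$ about $x_i$. Since $u>0$, the first Dirichlet eigenvalue of this ball is at least $\lambda_i^{-2}/9$. But $\rho/r_i\to0$, so the rescaled balls converge to a Euclidean ball and the eigenvalue is at most $C_n\rho^{-2}$. This is a contradiction if $\Lambda^2>9C_n$, and the first estimate follows.

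\emph{Step 3.} By the first estimate there is an $\epsilon\in(0,\frac14]$ such that \eqref{cond} holds whenever $\rho<|c|\le\epsilon$. For $r\le\epsilon/2$ we may therefore take $\tau=\epsilon/2$ in the derivation of \eqref{osc}. This gives the second estimate for $r\le\epsilon/2$, and for the remaining $r$ it is trivial. \qed

\subsection{Proof of Theorem \ref{key}}\label{sec:key}

Write $x=(|\xi_0|,\omega)$, $y=(|\sigma\xi_0|,\omega')$, $\theta_0=\theta(\xi_0)$ and $k_0=k(\xi_0)$. Since $\xi_0\in\Omega\setminus\ell$, the vectors $\xi_0$ and $\sigma\xi_0$ span a two-dimensional plane $\Pi$, which contains $\ell$. In particular $0<\theta_0<\pi$. We will use Kelvin's identity in $\R^n$,
\begin{equation}\label{kelvin}
\Delta\big(k^\alpha\,w\circ\sigma\big)=k^{\alpha+2}\,(\Delta w)\circ\sigma .
\end{equation}

\emph{Case 1: $d_M(\omega,\omega')<\theta_0$.} The function
$$
\varphi(\xi)=k(\xi)^\alpha u(|\sigma\xi|,\omega')-u(|\xi|,\omega)
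$$
touches $W[u]$ from above at $\xi_0$. Moreover, $\omega$ is a local maximum of $u(|x|,\cdot)$ and $\omega'$ is a local minimum of $u(|y|,\cdot)$. So the radial part of the Laplacian of $u$ is at least $\Delta u$ at $x$ and at most $\Delta u$ at $y$. The assertion follows from \eqref{kelvin}.

\emph{Case 2: $d_M(\omega,\omega')=\theta_0$.} Let $\gamma$ be a unit speed geodesic with $\gamma(0)=\omega$ and $\gamma(\theta_0)=\omega'$. Let $E_1,\dots,E_{n-2}$ be a parallel orthonormal frame of its normal bundle, and put
$$
\Phi(s,z)=\exp_{\gamma(s)}\Big(\sum_i z_iE_i(s)\Big).
$$
In these Fermi coordinates $\Phi^*h=ds^2+|dz|^2+O(|z|^2)$, and the coefficient of $ds^2$ is
\begin{equation}\label{fermi}
1-\langle R(s)z,z\rangle+O(|z|^3).
\end{equation}
Here $R(s)$ is the symmetric matrix of the curvature operator in the direction $\gamma'(s)$. By \eqref{ric}, $\tr R(s)=\Ric_h(\gamma',\gamma')\ge n-2$.

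Define $\Phi_0$ in the same way on $\mathbb S^{n-1}$, along the shorter arc from $\xi_0/|\xi_0|$ to $\sigma\xi_0/|\sigma\xi_0|$, using an orthonormal basis of $\Pi^\perp$ as the frame. For the sphere $R=I$, and $\Phi_0$ is a diffeomorphism near $[0,\theta_0]\times\{0\}$. Thus
$$
\tilde u\big(r\,\Phi_0(s,z)\big)=u\big(r,\Phi(s,z)\big)
$$
defines a $C^2$ function near $\xi_0$ and $\sigma\xi_0$ in $\R^n$. The two metrics agree to first order along $z=0$, and therefore
\begin{equation}\label{lap}
\Delta\tilde u(\xi_0)=\Delta u(x),\qquad\Delta\tilde u(\sigma\xi_0)=\Delta u(y).
\end{equation}

We would like to use $k^\alpha\,\tilde u\circ\sigma-\tilde u$ as a barrier. The corresponding pairs need not be admissible, so we correct them at second order.

Let $\xi=\xi_0+\zeta$ with $\zeta$ small, and let $\zeta^\perp$ be the component of $\zeta$ in $\Pi^\perp$. Parametrize the shorter arc from $\xi/|\xi|$ to $\sigma\xi/|\sigma\xi|$ with constant speed as $\Phi_0(s_\zeta(\tau),z_\zeta(\tau))$, $0\le\tau\le\theta_0$. It depends smoothly on $\zeta$. The differential of $\sigma$ at $\xi_0$ preserves $\Pi$ and acts on $\Pi^\perp$ as multiplication by $k_0$. Solving the Jacobi equation on the sphere we find, in $C^1([0,\theta_0])$,
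$$
s_\zeta(\tau)=\tau+O(|\zeta|),\qquad z_\zeta(\tau)=J(\tau)\,\zeta^\perp+O(|\zeta|^2),
$$
with the scalar function
$$
J(\tau)=\frac{\sin(\theta_0-\tau)}{|\xi_0|\sin\theta_0}+\frac{k_0\sin\tau}{|\sigma\xi_0|\sin\theta_0}.
$$
By \eqref{fermi}, the curve $\Phi(s_\zeta,z_\zeta)$ in $M$ has length $\theta(\xi)-Q(\zeta^\perp)+O(|\zeta|^3)$, where
$$
Q(z)=\frac12\int_0^{\theta_0}J(\tau)^2\,\big\langle(R(\tau)-I)z,z\big\rangle\,d\tau .
$$
The curvature assumption gives $\tr Q\ge0$. Hence the trace-free part $Q_0(z)=Q(z)-\frac{\tr Q}{n-2}|z|^2$ satisfies $Q_0\le Q$.

Fix $\epsilon>0$ and put $b(\zeta)=Q_0(\zeta^\perp)-\epsilon|\zeta|^2$. The curve
$$
\Gamma_\zeta(\tau)=\Phi\big(s_\zeta(\tau)+b(\zeta)\,\tau/\theta_0,\ z_\zeta(\tau)\big),\qquad0\le\tau\le\theta_0,
$$
has length $\theta(\xi)-Q(\zeta^\perp)+b(\zeta)+O(|\zeta|^3)$, which is at most $\theta(\xi)$ for small $\zeta$. Its endpoints therefore define an admissible pair for $\xi$, and the $C^2$ function
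$$
\varphi(\xi)=k(\xi)^\alpha\,u\big(|\sigma\xi|,\Gamma_\zeta(\theta_0)\big)-u\big(|\xi|,\Gamma_\zeta(0)\big)
$$
touches $W[u]$ from above at $\xi_0$. With $A=k_0^\alpha\frac{d}{ds}u(|y|,\gamma(s))|_{s=\theta_0}$ we have
$$
\varphi(\xi)=k(\xi)^\alpha\,\tilde u(\sigma\xi)-\tilde u(\xi)+A\,b(\zeta)+O(|\zeta|^3).
$$
Since $Q_0$ is trace-free, \eqref{kelvin} and \eqref{lap} give
$$
\Delta\varphi(\xi_0)=k_0^{\alpha+2}\Delta u(y)-\Delta u(x)-2nA\epsilon .
$$
As $A$ does not depend on $\epsilon$, the theorem follows. \qed

\section{Method of moving planes}\label{sec:planes}

In this section $g$ satisfies \eqref{g1} and \eqref{g2}, and $u$ is a positive solution of \eqref{eq} for which $v$ is bounded. We put
$$
V(t)=\max_M g'(v(t,\cdot)),\qquad P_1=\prod_{j=0}^{m-1}\Big(-\frac{d^2}{dt^2}+(a_j+1)^2\Big).
$$
Let $K>0$ be the decaying fundamental solution of $P_1$. It is the convolution of the functions $e^{-(a_j+1)|t|}/(2a_j+2)$. Theorem \ref{thm3} will be obtained from the following criterion.

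\begin{theorem}\label{crit}
Suppose that there are $T\in\R$, $\vartheta<1$ and a measurable function $\Psi$ on $\R$, bounded between two positive constants, such that
\begin{equation}\label{weight}
K*\big(1_{(T,\infty)}V\Psi\big)\le\vartheta\,\Psi\qquad\text{on }\R .
\end{equation}
Then $u$ is radial and strictly decreasing.
\end{theorem}

\subsection{Some preliminary estimates}

By interior $L^q$ estimates for \eqref{cyl}, $v$ is bounded in $C^{2m-1,1/2}(\R\times M)$. Let $u_j=(-\Delta)^ju$ and $v_j=r^{a_j}u_j$ for $0\le j\le m$. The functions $v_j$ are bounded and satisfy $L_jv_j=v_{j+1}$ for $j<m$, with $v_m=g(v)>0$. The zeroth order coefficient of $L_j$ is positive, so the maximum principle for bounded functions gives $v_j>0$, by downward induction on $j$. Thus
\begin{equation}\label{bounds}
0<u_j\le Cr^{-a_j},\qquad|\nabla u|\le Cr^{-a-1}.
\end{equation}
In particular, Lemma \ref{super} applies to $u$.

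For $\sigma$ of type (P) we write $W_j=W[u_j]$ and $N_j=(W_j)_-$, and we extend $N_j$ by zero outside $\Omega$. Let $\G$ be the Dirichlet Green operator of the larger half-space $\{\xi_1>0\}$.

\begin{lemma}\label{planes}
For every $\mu>0$ the following hold.
\begin{enumerate}
\item[(a)] $N_0\le C\xi_1|\xi|^{-a-1}$ in $\Omega$.
\item[(b)] $N_0\le\G^m\big(|\xi|^{-2m}V(\ln|\xi|)\,N_0\big)$ in $\Omega\setminus\ell$.
\item[(c)] If $W_0\ge0$, then $W_0>0$ in $\Omega\setminus\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\xi_1\ge|\xi|/4$, then (a) follows from $N_0\le\umax(|\xi|)$. Otherwise an admissible pair is joined by a path of length at most $2\xi_1<|\xi|/2$, and we use the gradient bound in \eqref{bounds}.

By Theorem \ref{key}, $-\Delta W_j\ge W_{j+1}$ in the barrier sense for $j<m$. By \eqref{bounds}, $N_j\le C|\xi|^{-a_j}$, and $2<a_{j+1}<n$. Hence Lemma \ref{pot}(a) applies and gives
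\begin{equation}\label{chain}
N_j\le\G_\Omega N_{j+1}\le\G N_{j+1}.
\end{equation}

Next, let $(x,y)$ be admissible for $\xi\in\Omega$ and put $r=|\xi|$. Since $|y|<r$,
$$
u_m(y)-u_m(x)\ge F(r,u(y))-F(r,u(x)).
$$
The right side is nonnegative if $u(y)\ge u(x)$. Otherwise, by Lemma \ref{super}(a),
$$
\umin(r)\le\umin(|y|)\le u(y)<u(x)\le\umax(r).
$$
As $M$ is connected, $v(\ln r,\cdot)$ takes all values between $r^au(y)$ and $r^au(x)$. The mean value theorem thus gives $N_m\le r^{-2m}V(\ln r)N_0$, and (b) follows from \eqref{chain}.

Finally, if $N_0=0$, then $N_m=0$, and all $N_j$ vanish by \eqref{chain}. So $-\Delta W_0\ge0$ in the barrier sense, and (c) follows from Lemmas \ref{pot}(b) and \ref{super}(b).
\end{proof}

\subsection{Proof of Theorem \ref{crit}}

The operator $\G$ acts as the Newtonian potential of the odd extension. On functions of the form $\xi_1|\xi|^{-a_j-1}\phi(\ln|\xi|)$, the operator $-\Delta$ raises $j$ by one and replaces $\phi$ by $(a_j+1-\partial_t)(a_{m-1-j}+1+\partial_t)\phi$. The product of these $m$ operators is $P_1$. Consequently, for bounded $\phi$,
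\begin{equation}\label{mode}
\G^m\big(\xi_1|\xi|^{-a-2m-1}\phi(\ln|\xi|)\big)=\xi_1|\xi|^{-a-1}(K*\phi)(\ln|\xi|).
\end{equation}
Moreover, the kernel of $\G^m$ is the antisymmetrized Riesz kernel, which is at most
\begin{equation}\label{kernel}
C|\xi-\eta|^{-2a}\min\big\{1,\ \xi_1\eta_1|\xi-\eta|^{-2}\big\}.
\end{equation}

Fix $\mu_1>0$. For $\mu\ge\mu_1$ put
$$
\Theta(\xi)=\xi_1|\xi|^{-a-1}\Psi(\ln|\xi|),\qquad\nu=\sup_{\Omega\setminus\ell}\frac{N_0}{\Theta},
$$
and let $E_\mu=\{\xi\in\Omega:\ W_0(\xi)<0,\ |\xi|\le e^T\}$. By Lemma \ref{planes}(a), $\nu$ is finite. We split the source in Lemma \ref{planes}(b) at $|\xi|=e^T$ and use \eqref{mode} and \eqref{weight}. This gives
$$
N_0\le\nu\vartheta\,\Theta+C\nu\,\G^m1_{E_\mu},
$$
where from now on $C$ may depend on $\mu_1$ but not on $\mu$.

We estimate the last term by \eqref{kernel}. If $\xi\in\Omega$ and $|\xi|\le2e^T$, then $\G^m1_{E_\mu}\le C|E_\mu|^{2m/n}$ and $\Theta\ge1/C$. If $|\xi|>2e^T$, then $\G^m1_{E_\mu}\le C|E_\mu|\,\xi_1|\xi|^{-2a-2}$. In both cases $\G^m1_{E_\mu}\le C|E_\mu|^{2m/n}\Theta$, and so
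$$
\nu\le\big(\vartheta+C|E_\mu|^{2m/n}\big)\,\nu .
$$
Hence there is an $\epsilon_0>0$ such that, for each $\mu\ge\mu_1$, either $W_0\ge0$ or $|E_\mu|\ge\epsilon_0$.

The set of $\mu\ge\mu_1$ with $W_0\ge0$ contains all large $\mu$, for which $E_\mu$ is empty, and it is closed. If $\mu_0$ belongs to it, then $|E_\mu|\to0$ as $\mu\to\mu_0$, by Lemma \ref{planes}(c) and dominated convergence. So the set is also relatively open. Since $\mu_1$ is arbitrary, $W_0\ge0$ for all $\mu>0$.

Given $r'<r$, choose $\xi,\eta$ with $|\xi|=r$, $|\eta|=r'$ and angle $\diam M$. After a rotation, $\eta=\sigma\xi$ with $\xi\in\Omega$ for a reflection of type (P). By \eqref{wide}, $\umax(r)\le\umin(r')$. Letting $r'\to r$ shows that $u$ is radial, and it is strictly decreasing by Lemma \ref{super}(a). \qed

\section{ODE analysis}\label{sec:ode}

\subsection{Proof of Theorem \ref{thm3}}

We construct the weight in \eqref{weight} from the functions $h_\pm$ below. They arise from Euclidean translations and their Kelvin transforms, and K\"onig \cite{Ko} uses their sum to prove nondegeneracy. Here we need their geometric mean.

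\begin{lemma}\label{geo}
Let $g$ satisfy \eqref{g1} and \eqref{g2}, and let $w$ be a solution of \eqref{ode} with $0<c_1\le w\le c_2$. Then $aw\pm w'\ge c_3>0$, where $c_3$ depends only on $c_1$, $g$, $m$ and $n$. Moreover, the function $\psi=\sqrt{a^2w^2-w'^2}$ satisfies
$$
K*\big(g'(w)\psi\big)<\psi\qquad\text{on }\R .
$$
\end{lemma}

\begin{proof}
The derivatives of $w$ up to order $2m$ are bounded, and each factor in \eqref{ode} has a positive inverse on bounded functions. So $\phi=-w''+a^2w$ is at least $g(c_1)\prod_{j\ge1}a_j^{-2}$. The first claim follows from
$$
(aw\pm w')(t)=\int_0^\infty e^{-as}\phi(t\pm s)\,ds .
$$

Put $h_\pm=e^{\pm t}(aw\pm w')$. Conjugating the factors of $P_1$ by $e^{\pm t}$ and using \eqref{ode} and \eqref{g1}, we find
$$
P_1h_\pm=e^{\pm t}\Big(a+2m\pm\frac{d}{dt}\Big)g(w)\ge g'(w)\,h_\pm .
$$
Both $h_\pm$ and $P_1h_\pm$ are $O(e^{|t|})$, while $a_j+1>1$ for all $j$. Therefore $h_\pm=K*P_1h_\pm\ge K*(g'(w)h_\pm)$. Since $\psi=\sqrt{h_+h_-}$, the Cauchy--Schwarz inequality gives
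$$
K*\big(g'(w)\psi\big)\le\big(K*(g'(w)h_+)\big)^{1/2}\big(K*(g'(w)h_-)\big)^{1/2}\le\psi .
$$
The first inequality is strict, because $K$ and $g'(w)$ are positive and $h_+/h_-$ is comparable to $e^{2t}$, hence not constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By the invariance of \eqref{cyl} under $t\mapsto-t$, we may assume that the hypothesis holds as $t\to+\infty$. It suffices to verify \eqref{weight}.

In case (a) we have $V(t)\to g'(0)$, and $g'(0)\int K<1$ by \eqref{g2}. So we may take $\Psi=1$ and $T$ large.

In case (b), every sequence $t_i\to\infty$ has a subsequence along which $v(t_i+\cdot,\cdot)$ converges in $C^{2m-1}_{\rm loc}$. The limit $w$ depends on $t$ only and satisfies the assumptions of Lemma \ref{geo}, with $c_1,c_2$ independent of the sequence. Fix $\omega_0\in M$. It follows that, for some $T_0$, the function
$$
\Psi(t)=\sqrt{a^2v(t,\omega_0)^2-\partial_tv(t,\omega_0)^2},\qquad t\ge T_0,
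$$
is well defined and bounded between positive constants. Along a subsequence as above, dominated convergence and Lemma \ref{geo} give
$$
\frac{K*(1_{(T_0,\infty)}V\Psi)(t_i)}{\Psi(t_i)}\ \longrightarrow\ \frac{K*(g'(w)\psi)(0)}{\psi(0)}<1 .
$$
Choosing $t_i$ to realize the upper limit of this quotient, we see that the upper limit is less than one. So the inequality in \eqref{weight} holds on $(T,\infty)$ for some $T\ge T_0$ and $\vartheta\in(0,1)$. Its left side is bounded and does not involve the values of $\Psi$ on $(-\infty,T]$. We complete the proof by setting $\Psi$ equal to a large constant on that half-line.
\end{proof}

\subsection{Proof of Theorem \ref{thm4}}

Under the assumptions of (i), $u$ is radial by Theorem \ref{thm1} or Theorem \ref{thm3}, so $v$ is a positive solution of \eqref{ode} with $g(s)=s^p$. Every such solution is a translate of some $v_\varepsilon$ with $0\le\varepsilon\le\varepsilon_0$. This is the phase plane analysis in \cite{CGS,Sc} for $m=1$, and it is contained in \cite[Theorem 1.1 and Proposition 2.1]{Ko} for $m\ge2$; see also \cite{FK1,WX}.

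For (ii), the assumption means that $v\in L^{p+1}(\R\times M)$. We claim that $\max_Mv(t,\cdot)\to0$ as $|t|\to\infty$. Suppose instead that $\max_Mv(t_i,\cdot)\ge\delta>0$ with $|t_i|\to\infty$. Let $z_i$ maximize $(1-|t-t_i|)^av$ on $\{|t-t_i|\le1\}$, and put $\lambda_i=(\delta/v(z_i))^{1/a}$. Then $\lambda_i\le1-|t(z_i)-t_i|$, and $v\le2^av(z_i)$ on the ball of radius $\lambda_i/2$ about $z_i$.

After rescaling this ball by $1/\lambda_i$, the function $\lambda_i^av$ is bounded by $2^a\delta$, equals $\delta$ at the center, and solves a uniformly elliptic equation with bounded right side. By interior estimates it is at least $\delta/2$ on a ball of fixed radius. Since $a(p+1)=n$, the integral of $v^{p+1}$ over $\{|t-t_i|\le1\}$ is bounded below independently of $i$. This contradicts $v\in L^{p+1}$ and proves the claim.

Thus $v$ is bounded and satisfies hypothesis (a) of Theorem \ref{thm3}. Part (i) applies, and the decay of $v$ forces $\varepsilon=0$. \qed

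\end{document}
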